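\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[paper=letterpaper,margin=.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\e}{\epsilon}

\begin{document}

\title{The moment problem for the critical two-dimensional Stochastic Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical two-dimensional Stochastic Heat Flow (SHF) is determined by its joint moments, although the moment problem for a single positive observable of the flow is indeterminate. It is enough to know the moments that involve at most four replicas at each time. Neither independence of increments nor a flow property is assumed. As a consequence, the method of moments is valid for convergence to the SHF, and we apply it to directed polymers in a pseudorandom environment. For the proof, we turn the equality of moments into an isometry between $L^2$ spaces, and we show that this isometry is multiplicative by exchanging one short time interval at a time.
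\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Stochastic Heat Equation (SHE) in two spatial dimensions,
\begin{equation*}
\partial_t Z = \tfrac12 \Delta Z + \sqrt{\beta}\, \xi Z, \qquad (t,x) \in \R \times \R^2,
\end{equation*}
driven by a spacetime white noise $\xi$. The equation has no classical meaning. If the noise is discretized or mollified and $\beta$ tends to zero in a critical window, the fundamental solution converges to a family of random measures $Z_{s,t}(dx,dy)$ on $\R^2 \times \R^2$, the critical \emph{Stochastic Heat Flow} (SHF) \cite{CSZ23, Tsa24}. The limit depends on a parameter $\theta \in \R$, which we fix. We use the normalization of \cite{Tsa24} and write $Z_{s,t}(g,h) := \int g(x) h(y) Z_{s,t}(dx,dy)$.

The moments of the SHF are explicit. For every $n$ and all $g_i, h_i \in L^2(\R^2)$,
\begin{equation}\label{eq:moment}
\E\Big[\prod_{i=1}^n Z_{s,t}(g_i,h_i)\Big] = \Big\langle \bigotimes_{i=1}^n g_i,\; Q_n(t-s) \bigotimes_{i=1}^n h_i \Big\rangle,
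\end{equation}
where $Q_n$ is the strongly continuous semigroup on $L^2(\R^{2n})$ of the \emph{delta Bose gas} \cite{GQT21, Tsa24}. In particular, $Q_1(t) = P_t$ is the heat semigroup. The moments grow doubly exponentially in $n$ \cite{GN25}, far beyond the range of Carleman's criterion, and the existing constructions of the SHF all use more than the moments to identify the limit. We ask whether the moments alone determine the flow.

\subsection{Main result}
Fix an interval $\TT \subset \R$. By a \emph{family} we mean any collection of real random variables $Y = \{Y_{s,t}(g,h)\}$ on a common probability space, indexed by $s<t$ in $\TT$ and $g,h \in C_c(\R^2)$. A \emph{monomial} is a finite product
\begin{equation*}
M(Y) = \prod_{j=1}^k Y_{s_j,t_j}(g_j,h_j), \qquad k \geq 0,
\end{equation*}
with repetitions allowed. Its \emph{depth} is $\max_u \#\{j : s_j < u < t_j\}$, the largest number of replicas present at one time. For a monomial of depth $d$, the number $\E[M(Z)]$ is obtained by composing the operators $Q_1, \dots, Q_d$.

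\begin{theorem}\label{thm:main}
Let $Y$ be a family. Suppose that for every monomial $M$ of depth at most four, $M(Y)$ is integrable and
\begin{equation*}
\E[M(Y)] = \E[M(Z)].
\end{equation*}
Then $Y$ and $Z$ have the same finite-dimensional distributions. In particular, the SHF is determined by its joint moments.
\end{theorem}

We do not assume that $Y$ has independent increments, satisfies the Chapman--Kolmogorov equation, or comes from positive measures. The theorem gives a method of moments, which needs no additional uniform integrability.

\begin{cor}\label{cor:method}
Let $Y^N$ be families such that $\E[M(Y^N)] \to \E[M(Z)]$ for every monomial $M$ of depth at most four. Then $Y^N \to Z$ in finite-dimensional distributions.
\end{cor}

Here is an application to a model with no independence or mixing in time. Take $\TT = [0,1]$. For an environment $\omega: \mathbb{Z} \times \mathbb{Z}^2 \to \{-1,1\}$, let $Z^N[\omega]$ be the family of diffusively rescaled partition functions of the directed polymer in \cite{CSZ23}. We take the inverse temperature $\beta_N$ in the critical window for independent fair signs, and we normalize so that this environment gives the limit $Z$. Put $B_N := \{1,\dots,N\} \times \{-2N,\dots,2N\}^2$.

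\begin{cor}\label{cor:polymer}
Let $\omega^N$ be random environments and $c>0$. Suppose that for large $N$,
\begin{equation}\label{eq:bias}
\Big|\E\Big[\prod_{z \in S} \omega^N(z)\Big]\Big| \leq e^{-cN} \qquad \text{for all } S \subset B_N \text{ with } 1 \leq |S| \leq 4N.
\end{equation}
Then $Z^N[\omega^N] \to Z$ in finite-dimensional distributions. For example, label the sites of $B_N$ by $a(z) = 1, \dots, |B_N|$, take a prime $\ell \in [2^N, 2^{N+1}]$ and a uniform residue $\zeta$ modulo $\ell$. Then \eqref{eq:bias} holds when $\omega^N(z)$ is $1$ if $\zeta + a(z)$ is a square modulo $\ell$, and $-1$ otherwise.
\end{cor}

In the example, the environment at order $N^3$ sites is a function of a single random integer with $N+1$ binary digits.

Theorem \ref{thm:main} cannot be proved by treating one observable at a time, as the next result shows.

\begin{prop}\label{prop:indet}
Let $s<t$, and let $g,h \in C_c(\R^2)$ be nonnegative and nonzero. Infinitely many probability measures on $[0,\infty)$ have the same moments as $Z_{s,t}(g,h)$.
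\end{prop}

\subsection{Proof idea}
The argument has two parts. We first construct a linear isometry $U$ from the $L^2$ space of $Z$ to that of $Y$. We then prove the product rule
\begin{equation}\label{eq:rule}
U(XG) = U(X)\, U(G)
\end{equation}
for every $X = Z_{s,t}(g,h)$ and every smooth bounded function $G$ of finitely many such variables. Taking $G$ to be a resolvent identifies the law of $Y$.

\subsubsection{The isometry}
Call a monomial of depth at most one a \emph{chain}. The flow on an interval of length $\delta$ changes an observable by $O(\delta^{2/5})$ in every $L^n$. Hence $G$ is an affine function of this piece of the flow, up to a squared error $O(\delta^{8/5})$. The projections onto affine functions of disjoint pieces commute, so it suffices to add the squared errors. This shows that chains span a dense subspace of $L^2$, and the substitution $M(Z) \mapsto M(Y)$ extends to an isometry $U$. Using the positivity of the cumulants of the SHF, we also show that every polynomial is a limit of linear combinations of chains in every $L^n$. This is why four replicas suffice.

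\subsubsection{The product rule}
Density of polynomials in $L^2$ does not imply determinacy, even on the real line, as the N-extremal measures show \cite{Sch17}. The usual remedy is density in $L^p$ for some $p>2$ \cite{Fug83}, which we do not know for the SHF. We use the flow property instead.

Write $X$ as a composition of about $N$ kernels, each belonging to a short interval, and move them out of $U(XG)$ one by one. A move is exact if $G$ depends polynomially on the interval in question, however it depends on the other intervals. By a Taylor expansion of high order, each move therefore has an error smaller than any power of $1/N$. Regularizing the kernels and summing the errors costs only a fixed power of $N$.

\subsection{Discussion}
The closest work is \cite{Tsa24}. There Tsai proved that the SHF is the only continuous measure-valued process with independent increments that satisfies the Chapman--Kolmogorov equation and \eqref{eq:moment} for $n \leq 4$. His Lindeberg argument uses the independence of increments of both processes being compared. Joint moments only say that polynomials of disjoint intervals are uncorrelated, and for moment indeterminate variables this is in general weaker than independence. Theorem \ref{thm:main} closes this gap and keeps the number four. We take from \cite{Tsa24} the Taylor expansion in the centered flow of a short interval. Proposition \ref{prop:short} is a version of the estimate \cite[Lemma 3.1]{Tsa24} behind that expansion, and we prove it in the form that we need.

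Gu and Tsai \cite{GT25} used the same expansion to show that the SHF is a black noise in the sense of \cite{Tsi04}. One therefore cannot solve the moment problem by recovering a Gaussian noise from the flow. They also suggested that polynomials may fail to approximate general observables of the SHF. Proposition \ref{prop:dense} shows that the approximation does hold in $L^2$.

Tsai \cite[Section 1.1]{Tsa24} expected the moment problem for $Z_{s,t}$ at a fixed pair of times to be ill-posed. Proposition \ref{prop:indet} confirms this for one pair of test functions. We do not decide it for the whole measure $Z_{s,t}$, nor whether four can be lowered in Theorem \ref{thm:main}.

\subsection{Literature Review}
The study of directed polymers through the delta Bose gas goes back to the replica computation of \cite{Kar87} in one dimension. In two dimensions, the second moment in the critical window was found in \cite{BC98}, the third in \cite{CSZ19}, and all moments in \cite{GQT21}, building on \cite{DR04}. Their growth is studied in \cite{GN25, LW26}. The Chapman--Kolmogorov equation for the SHF was established in \cite{CM24, Tsa24}, and martingale descriptions were obtained in \cite{Che25, Nak25}. The characterization in \cite{Tsa24} has been used to prove convergence to the SHF for wide classes of models with independent time increments \cite{DHP26, Sur26}. For the use of moment-based characterizations in one dimension, see \cite{Par25}.

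\subsection*{Outline}
Section \ref{sec:chains} contains the two approximation results, and Section \ref{sec:rule} proves the product rule. Both rely on a moment bound that is proved in Section \ref{sec:short}. We deduce Theorem \ref{thm:main} and the corollaries in Section \ref{sec:proof}. Appendix \ref{app:cumulant} treats the cumulants, and Appendix \ref{app:indet} proves Proposition \ref{prop:indet}.

\section{Approximation by chains}\label{sec:chains}
This section involves only the SHF. Since our results concern finitely many times at once, we assume from now on that $\TT$ is compact. We call $Z_{s,t}(g,h)$ with $g,h \in C_c(\R^2)$ an \emph{observable}, and write $Z_I := Z_{s,t}$ for $I = [s,t]$. Let $\cL := \bigcap_{n<\infty} L^n$, with the topology of convergence in every $L^n$. Multiplication is continuous on $\cL$.

For a closed interval $J \subset \TT$, let $\cF_J$ be the completed $\sigma$-algebra generated by the observables with $[s,t] \subset J$. Let $\cP_d(J)$ be the linear span of the monomials of depth at most $d$ in these observables, and let $\cA_J$ be the closure of $\cP_1(J)$ in $\cL$. We omit $J$ when $J = \TT$. Our goals are the following two propositions.

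\begin{prop}\label{prop:dense}
The space $\cP_1(J)$ is dense in $L^2(\cF_J)$.
\end{prop}

\begin{prop}\label{prop:algebra}
The space $\cA_J$ is closed under multiplication.
\end{prop}

\subsection{Random forms and the flow property}\label{sec:forms}
A \emph{random form} on a real separable Hilbert space $H$ is a bilinear map $A: H \times H \to \cL$ such that, for every $n$, there is a bounded operator $\E A^{\otimes n}$ on $H^{\otimes n}$ with
\begin{equation*}
\E\Big[\prod_{i=1}^n A(g_i,h_i)\Big] = \Big\langle \bigotimes_{i=1}^n g_i,\; (\E A^{\otimes n}) \bigotimes_{i=1}^n h_i \Big\rangle.
\end{equation*}
A bounded operator $K$ is identified with the deterministic form $\langle g, Kh \rangle$. By \eqref{eq:moment}, $Z_I$ is a random form on $L^2(\R^2)$, and
\begin{equation}\label{eq:crude}
\|Z_I(g,h)\|_n \leq C_n \|g\|_2 \|h\|_2 \qquad \text{uniformly in } I \subset \TT.
\end{equation}
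In particular, $Z_I(g,h) \in \cA_I$ for all $g,h \in L^2(\R^2)$. Linear combinations of tensor products of copies of $Z_I$ and bounded operators are also random forms, after extension by continuity. We set
\begin{equation*}
W_I := Z_I - P_{|I|}, \qquad Z_{t,t} := \mathrm{Id}.
\end{equation*}

Let $A,B$ be independent random forms. For an operator of finite rank $K = \sum_k |e_k\rangle\langle e_k'|$, define $(AKB)(g,h) := \sum_k A(g,e_k) B(e_k',h)$. Then
\begin{equation}\label{eq:compose}
\E (AKB)^{\otimes n} = (\E A^{\otimes n})\, K^{\otimes n}\, (\E B^{\otimes n}).
\end{equation}
If $K$ stays bounded and tends strongly to zero, then \eqref{eq:compose} for even $n$ gives $(AKB)(g,h) \to 0$ in $\cL$. Thus $AKB$ extends to all bounded $K$, it is continuous under bounded strong convergence of $K$, and \eqref{eq:compose} persists. We put $AB := A\,\mathrm{Id}\,B$. The same argument, changing one intermediate operator at a time, applies to longer products. It shows that the product is associative and multilinear. By passing to the limit from finite sums, we also see that integrating out one factor replaces it by its mean, and that $(AB) \otimes (A'B') = (A \otimes A')(B \otimes B')$ for the forms used below.

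Besides \eqref{eq:moment}, we use the following defining properties of the SHF \cite[Definition 1.2]{Tsa24}. The measures $Z_{s,t}$ are positive and vaguely continuous in $(s,t)$. The increments over intervals with disjoint interiors are independent. Finally,
\begin{equation}\label{eq:ck}
Z_{r,s} Z_{s,t} = Z_{r,t}, \qquad r \leq s \leq t.
\end{equation}
In \cite{Tsa24}, the left side of \eqref{eq:ck} is defined by integrating the two measures against convolution kernels $K_m$ that converge strongly to the identity. The case $n=2$ of \eqref{eq:compose} holds for such integrals by Fubini's theorem. Approximation by kernels of finite rank then identifies them with $(Z_{r,s} K_m Z_{s,t})(g,h)$, so the two definitions agree.

It follows that $L^2(\cF_J) = \bigotimes_i L^2(\cF_{I_i})$ for every finite partition of $J$ into intervals $I_i$. Let $\cF_I^c$ be the $\sigma$-algebra generated by the flow before and after $I$, and let $\E_I := \E[\,\cdot \mid \cF_I^c]$. For an observable $X = Z_{a,b}(g,h)$ and $I = [s,t] \subset [a,b]$, we have
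\begin{equation}\label{eq:V}
X - \E_I X = (Z_{a,s} W_I Z_{t,b})(g,h).
\end{equation}
Proposition \ref{prop:short} below shows that, for every $n$,
\begin{equation}\label{eq:short}
\|X - \E_I X\|_n \leq C(X,n)\, |I|^{2/5}.
\end{equation}

A \emph{smooth variable} is one of the form $G = f(X^1, \dots, X^m)$, where the $X^j$ are observables and $f$ is smooth and bounded, with bounded derivatives of all orders. An interval is \emph{admissible} for $G$ if its interior contains no time endpoint of any $X^j$. By cutting at these endpoints and dividing each piece into $N$ equal parts, we can partition any interval into $O(N)$ admissible intervals with lengths comparable to $1/N$.

\begin{lem}\label{lem:taylor}
Let $G$ be a smooth variable and $d \geq 1$. For each admissible interval $I$ there is $G_{I,d} \in \cL$ such that
\begin{equation*}
\|G - G_{I,d}\|_n \leq C(G,d,n)\, |I|^{2(d+1)/5} \qquad \text{for every } n.
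\end{equation*}
Moreover, $G_{I,d}$ is a limit in $\cL$ of finite sums of terms $AB$, where $B \in \cL$ is $\cF_I^c$-measurable and $A$ is a product of at most $d$ variables $W_I(e,e')$ with $e,e' \in L^2(\R^2)$.
\end{lem}
\begin{proof}
Put $V^j := X^j - \E_I X^j$. Let $G_{I,d}$ be the Taylor polynomial of degree $d$ of $f$ at $(\E_I X^j)_j$, evaluated at the increment $(V^j)_j$. Its coefficients are bounded and $\cF_I^c$-measurable. Since $I$ is admissible, each $V^j$ is zero or has the form \eqref{eq:V}. Approximating the compositions in \eqref{eq:V} by finite sums gives the second assertion. The remainder is at most $C \sum_j |V^j|^{d+1}$, so the first follows from \eqref{eq:short}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dense}}
We may take $\TT = J$. Smooth variables are dense in $L^2(\cF_J)$, so it suffices to approximate one of them, say $G$. Partition $J$ into admissible intervals $I_i$ as above. Let $H_i \subset L^2(\cF_{I_i})$ be the closed span of $1$ and the variables $Z_{I_i}(g,h)$. Let $\Pi_i$ be the orthogonal projection onto $H_i$, acting on the $i$-th factor of $\bigotimes_i L^2(\cF_{I_i})$.

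The projections $\Pi_i$ commute. Hence $\mathrm{Id} - \prod_i \Pi_i \leq \sum_i (\mathrm{Id} - \Pi_i)$ as quadratic forms, just as in the Efron--Stein inequality. The variable $G_{I_i,1}$ lies in the range of $\Pi_i$, so Lemma \ref{lem:taylor} gives
\begin{equation*}
\Big\|G - \prod_i \Pi_i G\Big\|_2^2 \leq \sum_i \|G - G_{I_i,1}\|_2^2 \leq C N \cdot N^{-8/5} \longrightarrow 0.
\end{equation*}
The range of $\prod_i \Pi_i$ is $\bigotimes_i H_i$, which is contained in the $L^2$ closure of $\cP_1(J)$. \qed

\subsection{Proof of Proposition \ref{prop:algebra}}
By continuity of multiplication, we only need to treat the product of two chains. Cut $J$ at all their endpoints into intervals $J_k$, apply \eqref{eq:ck}, and approximate the compositions by finite sums. The product becomes a limit in $\cL$ of linear combinations of terms $\prod_k A_k$, where $A_k$ is a product of at most two variables $Z_{J_k}(e,e')$. If each $A_k$ belongs to $\cA_{J_k}$, then $\prod_k A_k \in \cA_J$, because chains on disjoint intervals multiply to a chain. By \eqref{eq:crude} and bilinearity, it remains to prove that, for every interval $J$,
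\begin{equation*}
XX' \in \cA_J, \qquad \text{where } X = Z_J(g,h),\quad X' = Z_J(g',h'), \quad 0 \leq g,g',h,h' \in C_c(\R^2).
\end{equation*}

Let $N$ be a power of two, and divide $J$ into $N$ intervals $I_i$ of equal length. Define random forms on $L^2(\R^4)$ by
\begin{equation}\label{eq:RT}
S_i := Z_{I_i} \otimes Z_{I_i}, \qquad R_i := W_{I_i} \otimes W_{I_i} - \E[W_{I_i} \otimes W_{I_i}], \qquad T_i := S_i - R_i.
\end{equation}
Write $[A] := A(g \otimes g', h \otimes h')$. Then $XX' = [S_1 \cdots S_N]$, and we approximate it by
\begin{equation*}
F_N := [T_1 \cdots T_N].
\end{equation*}
In a tensor product basis, each matrix entry of $T_i$ is an affine function of two entries of $Z_{I_i}$. Hence $F_N \in \cA_J$.

For operators on function spaces, write $K \succeq K'$ if $K - K'$ maps nonnegative functions to nonnegative functions. Lemma \ref{lem:cumulant} gives
\begin{equation}\label{eq:domination}
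\E S_i^{\otimes n} \succeq \E T_i^{\otimes n} \succeq 0, \qquad \E[Z_{I_i} \otimes T_i] \succeq 0, \qquad \E[Z_{I_i} \otimes R_i] \succeq 0.
\end{equation}
The first of these and \eqref{eq:compose} yield $\E[F_N^n] \leq \E[(XX')^n]$. Thus $(F_N)$ is bounded in every $L^n$.

We next show that $F_N \to XX'$ weakly. Let $\Gamma$ be a chain with nonnegative test functions whose endpoints are dyadic points of $J$. Take $N$ so large that these are points of the partition. Fix a nonnegative unit vector $\varphi \in L^2(\R^2)$. By \eqref{eq:ck} and the identity
\begin{equation*}
\big(|\varphi\rangle\langle e|\big)\, Z_{s,t}\, \big(|e'\rangle\langle\varphi|\big) = Z_{s,t}(e,e')\, |\varphi\rangle\langle\varphi|,
\end{equation*}
we can write $\Gamma = (\Gamma_1 \cdots \Gamma_N)(\varphi,\varphi)$. Here each $\Gamma_i$ is either the identity or $K Z_{I_i} K'$ with deterministic $K,K' \succeq 0$. From \eqref{eq:domination} and $\E R_i = 0$, we get $\E[\Gamma_i \otimes R_i] \succeq 0$ and $\E[\Gamma_i \otimes S_i] \succeq \E[\Gamma_i \otimes T_i] \succeq 0$. Now multiply the identity
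\begin{equation*}
XX' - F_N = \sum_{i=1}^N [S_1 \cdots S_{i-1} R_i T_{i+1} \cdots T_N]
\end{equation*}
by $\Gamma$ and take expectations. By independence, each summand becomes a matrix element, between nonnegative functions, of a product of the operators just listed. It is nonnegative, and it can only increase if each $T_j$ is replaced by $S_j$. With $V_i := X - \E_{I_i} X$ and $V_i' := X' - \E_{I_i} X'$, we have
\begin{equation*}
[S_1 \cdots S_{i-1} R_i S_{i+1} \cdots S_N] = V_i V_i' - \E_{I_i}[V_i V_i'].
\end{equation*}
At most one factor of $\Gamma$ depends on $I_i$, so \eqref{eq:short} also gives $\|\Gamma - \E_{I_i}\Gamma\|_2 \leq C N^{-2/5}$. By H\"older's inequality,
\begin{equation*}
0 \leq \E[\Gamma (XX' - F_N)] \leq \sum_{i=1}^N \E\big[(\Gamma - \E_{I_i}\Gamma)\, V_i V_i'\big] \leq C N \cdot N^{-6/5} \longrightarrow 0.
\end{equation*}

Observables are continuous in $\cL$ as functions of their endpoints, by the continuity of $Z$ and \eqref{eq:crude}. Together with Proposition \ref{prop:dense}, this shows that the chains $\Gamma$ above span a dense subspace of $L^2(\cF_J)$. Since $(F_N)$ is bounded in $L^n$, it converges weakly to $XX'$ in $L^n$ for each $n \geq 2$. A closed subspace is weakly closed. Hence $XX'$ lies in the $L^n$ closure of $\cP_1(J)$ for every $n$, which means that $XX' \in \cA_J$. \qed

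\section{The product rule}\label{sec:rule}
Let $Y$ be as in Theorem \ref{thm:main}. If $p$ is a linear combination of monomials of depth at most two, then $\E[p(Y)^2] = \E[p(Z)^2]$. The substitution $p(Z) \mapsto p(Y)$ is thus a well-defined linear isometry on $\cP_2$. By Proposition \ref{prop:dense}, it extends to a linear isometry $U$ from $L^2(\cF)$ into the $L^2$ space of $Y$, and $U1 = 1$. The aim of this section is to prove \eqref{eq:rule}.

\begin{prop}\label{prop:rule}
For every observable $X$ and every smooth variable $G$, we have $U(XG) = U(X)U(G)$.
\end{prop}

\subsection{Exchanging one interval}
We begin with two cases in which multiplicativity follows by continuity.

\begin{lem}\label{lem:easy}
We have $U(AB) = U(A)U(B)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $A, B \in \cA$;
\item[(b)] $A \in L^2(\cF_I)$ and $B \in L^2(\cF_I^c)$ for some interval $I$.
\end{enumerate}
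In addition, $\|U(A)\|_4 = \|A\|_4$ for $A \in \cA$.
\end{lem}
\begin{proof}
For $A,B \in \cP_1$ the identity holds by the definition of $U$ on $\cP_2$. In case (a), choose $A_m, B_m \in \cP_1$ converging to $A,B$ in $L^4$. In case (b), use Proposition \ref{prop:dense} on $I$ and on the two complementary intervals to choose $A_m \in \cP_1(I)$ and $\cF_I^c$-measurable $B_m \in \cP_1$ converging in $L^2$. Then $A_m B_m \to AB$ in $L^2$, by H\"older's inequality in case (a) and by independence in case (b). Since $U(A_m)U(B_m) \to U(A)U(B)$ in $L^1$, the identity passes to the limit. Finally, (a) gives $\|U(A)\|_4^2 = \|U(A^2)\|_2 = \|A\|_4^2$.
\end{proof}

For $A \in \cA$ and $F \in L^4(\cF)$, define the defect
\begin{equation*}
D(A,F) := U(AF) - U(A)U(F).
\end{equation*}
It is bilinear, and H\"older's inequality gives
\begin{equation}\label{eq:defect}
\|D(A,F)\|_{4/3} \leq \|AF\|_2 + \|U(A)\|_4 \|U(F)\|_2 \leq 2 \|A\|_4 \|F\|_4.
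\end{equation}

\begin{lem}\label{lem:exchange}
Let $G$ be a smooth variable and $k \geq 1$. There is a constant $C = C(G,k)$ such that
\begin{equation*}
\|D(A, BG)\|_{4/3} \leq C\, \|A\|_4 \|B\|_8\, |I|^k
\end{equation*}
for every admissible interval $I$, every $A \in \cA_I$ and every $\cF_I^c$-measurable $B \in \cL$.
\end{lem}
\begin{proof}
Let $A' \in \cA_I$, and let $B' \in \cL$ be $\cF_I^c$-measurable. Using parts (b), (a) and (b) of Lemma \ref{lem:easy} in turn,
\begin{equation*}
U(AA'B') = U(AA')U(B') = U(A)U(A')U(B') = U(A)U(A'B').
\end{equation*}
So $D(A,A'B') = 0$. By Lemma \ref{lem:taylor} and Proposition \ref{prop:algebra}, the variable $B G_{I,d}$ is a limit in $L^4$ of finite sums of such products $A'B'$. Thus \eqref{eq:defect} gives $D(A, BG_{I,d}) = 0$, and then
\begin{equation*}
\|D(A,BG)\|_{4/3} \leq 2 \|A\|_4 \|B\|_8 \|G - G_{I,d}\|_8.
\end{equation*}
Apply Lemma \ref{lem:taylor} with $2(d+1)/5 \geq k$.
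\end{proof}

\subsection{Proof of Proposition \ref{prop:rule}}
By linearity, we may assume that $X = Z_{a,b}(g,h)$ with $g,h \geq 0$. Choose a partition $a = t_0 < \dots < t_r = b$ into $r = O(N)$ intervals that are admissible for $G$ and have lengths comparable to $1/N$. Constants below do not depend on $N$.

We first regularize the flow by switching it off near the points $t_i$. For large $N$, set
\begin{equation*}
\e := N^{-3}, \qquad I_i := [t_{i-1} + \e,\, t_i - \e], \qquad L_i := P_\e Z_{I_i} P_\e, \qquad X_N := (L_1 \cdots L_r)(g,h).
\end{equation*}
The complement of $\bigcup_i I_i$ in $[a,b]$ consists of $r+1$ gaps of length at most $2\e$. The variable $X_N$ is obtained from $X$ by applying $\E_I$ for each gap $I$. These operators are contractions, so \eqref{eq:short} gives
\begin{equation}\label{eq:gaps}
\|X - X_N\|_2 \leq C N \e^{2/5} = C N^{-1/5}.
\end{equation}

Let $\phi_x$ be the heat kernel at time $\e$ centered at $x \in \R^2$, so that $\|\phi_x\|_2 \leq \e^{-1/2}$. Put $u_0 := g$ and $v_r := h$. For $1 \leq i \leq r$, define the following elements of $\cA$:
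\begin{gather*}
k_i(x,y) := Z_{I_i}(\phi_x,\phi_y), \\
u_i(y) := (L_1 \cdots L_{i-1} P_\e Z_{I_i})(g,\phi_y), \qquad v_{i-1}(x) := (Z_{I_i} P_\e L_{i+1} \cdots L_r)(\phi_x,h).
\end{gather*}
They depend continuously in $\cL$ on $x$ and $y$. The variable $u_i(y)$ is a conditional expectation of $Z_{a,t_i - \e}(g,\phi_y) \geq 0$. Hence $\|u_i(y)\|_1 = P_{t_i - a}g(y) \leq C e^{-|y|}$, and $\|u_i(y)\|_{16} \leq C\e^{-1/2}$ by \eqref{eq:crude}. The same bounds hold for $v_i$. Interpolating between $L^1$ and $L^{16}$, and using \eqref{eq:crude} for $k_i$, we obtain
\begin{equation}\label{eq:kernels}
\|u_i(x)\|_8 + \|v_i(x)\|_8 \leq C \e^{-1/2} e^{-|x|/15}, \qquad \|k_i(x,y)\|_8 \leq C \e^{-1}.
\end{equation}
The contractions $\int_{|x| \leq R} |\phi_x\rangle\langle\phi_x|\, dx$ converge strongly to $P_{2\e}$ as $R \to \infty$. By the continuity of the composition and $\int g(x) \phi_x\, dx = P_\e g$, we have
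\begin{equation}\label{eq:recursion}
u_i(y) = \int u_{i-1}(x) k_i(x,y)\, dx, \qquad v_{i-1}(x) = \int k_i(x,y) v_i(y)\, dy, \qquad X_N = \int g v_0 = \int u_r h.
\end{equation}
These integrals converge absolutely in $L^4$ by \eqref{eq:kernels}.

We now interpolate between the two sides of the product rule. For $0 \leq i \leq r$, set
\begin{equation*}
M_i := \int U(u_i(x))\; U(v_i(x) G)\, dx.
\end{equation*}
The integral converges absolutely in $L^1$. By \eqref{eq:recursion}, $M_0 = U(X_N G)$ and $M_r = U(X_N)U(G)$. The bounded operator $U$ commutes with the integrals in \eqref{eq:recursion}, and Lemma \ref{lem:easy}(a) gives $U(u_{i-1}(x) k_i(x,y)) = U(u_{i-1}(x))\, U(k_i(x,y))$. Expanding $v_{i-1}$ in $M_{i-1}$ and $u_i$ in $M_i$, we find
\begin{equation*}
M_{i-1} - M_i = \iint U(u_{i-1}(x))\; D\big(k_i(x,y),\, v_i(y) G\big)\, dx\, dy.
\end{equation*}
Here $k_i(x,y) \in \cA_{I_i}$, and $v_i(y)$ is $\cF_{I_i}^c$-measurable. Lemma \ref{lem:exchange} with exponent $8$, together with \eqref{eq:kernels}, yields
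\begin{equation*}
\|M_{i-1} - M_i\|_1 \leq C N^{-8} \iint \|u_{i-1}(x)\|_4\, \|k_i(x,y)\|_4\, \|v_i(y)\|_8\, dx\, dy \leq C N^{-8} \e^{-2} = C N^{-2}.
\end{equation*}
Summing over $i$ gives $\|U(X_N G) - U(X_N)U(G)\|_1 \leq C/N$. Since $G$ is bounded, \eqref{eq:gaps} allows us to send $N \to \infty$. \qed

\section{A short-time bound for the moments}\label{sec:short}
We now supply the estimate \eqref{eq:short}, starting from the formula for $Q_n$. Fix $n \geq 2$ and let $\hk(t,x)$ be the heat kernel on $\R^{2n} = (\R^2)^n$. For a pair $\alpha = \{i,j\} \subset \{1,\dots,n\}$, let $H_\alpha := \{x : x_i = x_j\}$, with Lebesgue measure in its $n-1$ free planar coordinates. Put $H_0 := \R^{2n}$ and
\begin{equation*}
\mathsf{j}(t) := \int_0^\infty \frac{t^{u-1} e^{\theta u}}{\Gamma(u)}\, du.
\end{equation*}
For labels $\alpha, \beta$, each a pair or $0$, let $K_{\alpha\beta}(t)$ be the operator from functions on $H_\beta$ to functions on $H_\alpha$ with the following kernel. It is $\hk(t,x-y)$ if $\alpha \neq \beta$, and $16\pi^2 t\, \mathsf{j}(t)\, \hk(t,x-y)$ if $\alpha = \beta$ is a pair. With $*$ denoting convolution in time, we have \cite{GQT21}
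\begin{equation}\label{eq:diagram}
Q_n(t) = P_t^{\otimes n} + \sum_{m \geq 1}\ \sum_{\alpha_1, \dots, \alpha_m} \big(K_{0\alpha_1} * K_{\alpha_1\alpha_1} * K_{\alpha_1\alpha_2} * \cdots * K_{\alpha_m\alpha_m} * K_{\alpha_m 0}\big)(t),
\end{equation}
where the inner sum is over pairs with $\alpha_k \neq \alpha_{k+1}$. The kernel of $Q_n(t)$ is nonnegative and symmetric. By inclusion--exclusion, the operator $\mathcal{W}_n(t) := \E W_{[0,t]}^{\otimes n}$ is the sum of those terms in \eqref{eq:diagram} for which $\alpha_1 \cup \dots \cup \alpha_m = \{1,\dots,n\}$.

We quote the following bounds from \cite[Section 2.1]{Tsa24}, which builds on \cite{GQT21} and \cite[Lemma 6.8]{CSZ23}. Let $1<p<\infty$ and $1/p + 1/q = 1$, and let $\|\cdot\|$ denote the operator norm from $L^p$ to $L^p$. For distinct pairs $\alpha,\beta$ and $0 < t \leq 1/2$,
\begin{equation}\label{eq:blocks}
\begin{gathered}
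\|K_{0\alpha}(t)\| \leq C t^{-1/q}, \qquad \|K_{\alpha 0}(t)\| \leq C t^{-1/p}, \qquad \|K_{\alpha\beta}(t)\| \leq C t^{-1},\\
\Big\|\int_0^1 K_{\alpha\beta}(\tau)\, d\tau\Big\| \leq C, \qquad \|K_{\alpha\alpha}(t)\| = 4\pi\, \mathsf{j}(t) \leq C t^{-1} |\log t|^{-2}.
\end{gathered}
\end{equation}
The next lemma uses the summation argument of \cite[Section 8]{GQT21} and the comparison of heat kernels in \cite{ST24}. Define
\begin{equation*}
\rho(x) := 2^{-1/2} \max_i \min_{j \neq i} |x_i - x_j|.
\end{equation*}

\begin{lem}\label{lem:weighted}
Fix $n \geq 2$ and $1<p<\infty$. There are $t_0 \in (0,1/4)$ and $C$ with the following property. For $0 < t \leq t_0$, there is a nonnegative kernel $\widetilde Q(t)$ with $\|\widetilde Q(t)\| \leq C$ such that
\begin{equation*}
Q_n(t;x,y) \leq e^{-|x-y|/\sqrt{t}}\, \widetilde Q(t;x,y), \qquad 0 \leq \mathcal{W}_n(t;x,y) \leq e^{-\rho(x)/\sqrt{t}}\, \widetilde Q(t;x,y).
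\end{equation*}
\end{lem}
\begin{proof}
Define $\widetilde Q(t)$ by replacing every $\hk(\tau,z)$ in \eqref{eq:diagram} with $e^{|z|/\sqrt t}\,\hk(\tau,z)$. Each term of \eqref{eq:diagram} is an integral over broken lines from $x$ to $y$ that visit $H_{\alpha_1}, \dots, H_{\alpha_m}$. The replacement multiplies the integrand by $\exp(\text{length}/\sqrt t)$. The length is at least $|x-y|$. It is also at least $\rho(x)$ when the pairs cover $\{1,\dots,n\}$, since the distance from $x$ to $H_{\{i,j\}}$ is $|x_i - x_j|/\sqrt2$. This proves the pointwise bounds.

For $\tau \leq t$ we have $e^{|z|/\sqrt t}\, \hk(\tau,z) \leq C \hk(2\tau,z)$. This bounds the free term. Consider a term with $m$ pairs, which has $2m+1$ factors. Assign the weights
\begin{equation*}
w = t^{1/p},\quad t^{1/q},\quad 1,\quad |\log t|^{-1}
\end{equation*}
to the factors of types $K_{0\alpha}$, $K_{\alpha 0}$, $K_{\alpha\beta}$, $K_{\alpha\alpha}$, respectively. By \eqref{eq:blocks}, the integral over $\tau \in [0,t]$ of a modified factor has norm at most $Cw$.

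One of the $2m+1$ times in the convolution is at least $t/(2m+1)$. For such a time $\tau$, we have $\hk(2\tau,z) \leq (2m+1)^n \hk(2t,z)$. The corresponding factor is then dominated by a kernel that does not depend on $\tau$ and has norm at most $C(2m+1)^n w/t$. All kernels are nonnegative, so we may integrate the other $2m$ times freely over $[0,t]$. The product of all the weights is $t |\log t|^{-m}$. The term therefore has norm at most $C^{2m+1}(2m+1)^{n+1}|\log t|^{-m}$. There are at most $n^{2m}$ terms with $m$ pairs, so the sum is uniformly bounded for small $t_0$.
\end{proof}

\begin{prop}\label{prop:short}
Let $X = Z_{a,b}(g,h)$ be an observable and $n \geq 1$. There is a constant $C$ such that $\|X - \E_I X\|_n \leq C |I|^{2/5}$ for all intervals $I \subset [a,b]$.
\end{prop}
\begin{proof}
We may assume that $n$ is even. Apply Lemma \ref{lem:weighted} with $p = 10$. Write $I = [s,t]$ and $\delta = t-s$. Since $\|X - \E_I X\|_n \leq 2\|X\|_n$, we may also assume that $\delta \leq t_0$. Put $\psi := Q_n(s-a) g^{\otimes n}$ and $\psi' := Q_n(b-t) h^{\otimes n}$.

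The first bound in Lemma \ref{lem:weighted} shows that $Q_n(\tau)$ is uniformly bounded for the norm $\|e^{|x|} \cdot\|_{10}$ when $\tau \leq t_0$. By the semigroup property, $\|e^{|x|}\psi\|_{10} + \|\psi'\|_{10} \leq C$. Using \eqref{eq:V}, \eqref{eq:compose}, the second bound in Lemma \ref{lem:weighted} and H\"older's inequality, we get
\begin{equation*}
\E[(X - \E_I X)^n] = \langle \psi, \mathcal{W}_n(\delta) \psi' \rangle \leq C \big\|e^{-\rho/\sqrt\delta}\, \psi\big\|_{10/9} \leq C \Big(\int_{\R^{2n}} e^{-\rho(x)/\sqrt\delta - |x|}\, dx\Big)^{4/5}.
\end{equation*}

It remains to bound the integral by $C\delta^{n/2}$. Given $x$, join each index $i$ to an index $j \neq i$ that minimizes $|x_i - x_j|$. This graph has no isolated vertex, so it has a spanning forest $F$ with at least $n/2$ edges. Moreover, $\rho(x) \geq (2n)^{-1} \sum_{\{i,j\} \in F} |x_i - x_j|$. For a fixed forest, take as coordinates the differences along the edges and one point in each component. Each edge contributes a factor $C\delta$ to the integral, and each component contributes a constant thanks to $e^{-|x|}$. Summing over the finitely many forests proves the bound.
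\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S$ be a real linear combination of observables of $Z$. Then $U(S)$ is the same linear combination for $Y$. Extend $U$ to complex variables by linearity. For $z \in \mathbb{C} \setminus \R$, the real and imaginary parts of $G := (S - z)^{-1}$ are smooth variables. By Proposition \ref{prop:rule},
\begin{equation*}
(U(S) - z)\, U(G) = U((S-z)G) = U1 = 1.
\end{equation*}
Since $U$ preserves inner products and fixes $1$, it preserves expectations. Hence
\begin{equation*}
\E[(U(S) - z)^{-1}] = \E[U(G)] = \E[(S-z)^{-1}].
\end{equation*}
The Stieltjes transform determines a probability measure, so $U(S)$ and $S$ have the same law. The Cram\'er--Wold theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:method}]
Every coordinate of $Y^N$ is tight, because its second moment converges. By the theorems of Prokhorov, Tychonoff and Kolmogorov, every subsequence has a subnet along which all finite-dimensional distributions converge to those of a family $Y$. It suffices to check that $Y$ satisfies the hypothesis of Theorem \ref{thm:main}.

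Let $p$ be a linear combination of monomials of depth at most two. Lower semicontinuity gives $\E[p(Y)^2] \leq \E[p(Z)^2]$. Thus the substitution $p(Z) \mapsto p(Y)$ is a well-defined contraction on $\cP_2$. If $p$ is a linear combination of chains, then $\E[p(Y^N)^4]$ converges, so uniform integrability gives $\E[p(Y)^2] = \E[p(Z)^2]$. The contraction is therefore isometric on $\cP_1$. By Proposition \ref{prop:dense}, it is isometric on all of $\cP_2$, and it preserves inner products.

Finally, a monomial of depth at most four is a product of four chains. To see this, take its intervals in order of their left endpoints and assign each to a chain that is not occupied at that moment. The expectation of the monomial is thus an inner product of two elements of $\cP_2$, and it is the same for $Y$ and $Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polymer}]
Let $\omega$ consist of independent fair signs. By \cite[Theorems 1.1 and 6.1]{CSZ23}, $Z^N[\omega]$ converges to the SHF in finite-dimensional distributions, and each of its coordinates is bounded in every $L^n$. Hence $\E[M(Z^N[\omega])] \to \E[M(Z)]$ for every monomial $M$.

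For signs, the normalized weight of a site $z$ is $1 + \sigma_N \omega(z)$, where $\sigma_N = \tanh \beta_N \to 0$. A coordinate of $Z^N[\omega]$ is a sum, over simple random walk paths, of the product of these weights along the path times a deterministic coefficient. The absolute values of the coefficients have a bounded sum. The paths start within distance $O(\sqrt N)$ of the origin, so for large $N$ only sites of $B_N$ occur.

Let $M$ have depth at most four. Expand the products and use $\omega(z)^2 = 1$. This gives an identity valid for every environment of signs,
\begin{equation*}
M(Z^N[\omega]) = \sum_{S \subset B_N,\ |S| \leq 4N} c_S \prod_{z \in S} \omega(z), \qquad \sum_S |c_S| \leq C (1 + \sigma_N)^{4N} = e^{o(N)}.
\end{equation*}
For independent fair signs the expectation is $c_\emptyset$. Under \eqref{eq:bias} it differs from $c_\emptyset$ by at most $e^{-cN + o(N)}$. Corollary \ref{cor:method} now applies.

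The example is the quadratic character construction of \cite{AGHP92}. For large $N$ the labels $a(z)$ are distinct modulo $\ell$. Weil's bound states that the sum over $\zeta$ of the Legendre symbol of $\prod_{z \in S}(\zeta + a(z))$ has absolute value at most $(|S|-1)\sqrt{\ell}$. The product vanishes for exactly $|S|$ values of $\zeta$. The left side of \eqref{eq:bias} is therefore at most $2|S|\ell^{-1/2} \leq 8N 2^{-N/2}$.
\end{proof}

\appendix
\section{A cumulant inequality}\label{app:cumulant}
Fix an interval $I$. Let $\kappa_n$ be the bounded operator on $L^2(\R^{2n})$ such that $\langle \bigotimes_i g_i, \kappa_n \bigotimes_i h_i \rangle$ is the joint cumulant of $Z_I(g_1,h_1), \dots, Z_I(g_n,h_n)$.

\begin{lem}\label{lem:cumulant}
We have $\kappa_n \succeq 0$ for all $n$. Consequently, \eqref{eq:domination} holds.
\end{lem}
\begin{proof}
Consider the SHE with noise mollified in space by a nonnegative function. Its moments converge to \eqref{eq:moment} in the critical window \cite[Theorem 1.6]{GQT21}. By the Feynman--Kac formula, they are equal to
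\begin{equation*}
\int_{\R^{2n}} \prod_i g_i(x_i)\; \mathbf{E}_x\Big[\prod_i h_i(B^i_{|I|}) \prod_{i<j} e^{\Lambda_{ij}}\Big]\, dx,
\end{equation*}
where the $B^i$ are independent Brownian motions and $\Lambda_{ij} \geq 0$ depends only on $B^i$ and $B^j$. Write $e^{\Lambda_{ij}} = 1 + (e^{\Lambda_{ij}} - 1)$ and expand the product into a sum over graphs, as in the Mayer expansion. The contribution of a graph factors over its components. Hence the joint cumulant is the sum over connected graphs, and it is nonnegative when all $g_i,h_i \geq 0$. This property passes to the limit. Every nonnegative function in $L^2(\R^{2n})$ is a limit of sums of nonnegative tensor products, so $\kappa_n \succeq 0$.

Let $S,R,T$ be defined by \eqref{eq:RT} for the interval $I$, and write $P = P_{|I|} = \kappa_1$ and $W = W_I$. The operator $\E Z_I^{\otimes n}$ is the sum of $\bigotimes_{B \in \pi} \kappa_{|B|}$ over the partitions $\pi$ of $\{1,\dots,n\}$, each factor acting on the coordinates in $B$. The operator $\E W^{\otimes n}$ is the same sum over partitions with no singletons. Since
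\begin{equation*}
T = P \otimes P + \kappa_2 + W \otimes P + P \otimes W,
\end{equation*}
the operator $\E T^{\otimes n}$ is the sum over those partitions of $\{1,\dots,2n\}$ in which, for each $j$, either $\{2j-1,2j\}$ is a block or at least one of $2j-1, 2j$ is a singleton. Each such partition occurs once. This proves $\E S^{\otimes n} \succeq \E T^{\otimes n} \succeq 0$. Finally, $\E[Z_I \otimes R] = \kappa_3 \succeq 0$ and $\E[Z_I \otimes T] = \E Z_I^{\otimes 3} - \kappa_3 \succeq 0$.
\end{proof}

\section{An indeterminate marginal}\label{app:indet}
We prove Proposition \ref{prop:indet} by combining Stieltjes' classical example \cite{Sch17} with Ehrhard's inequality. The use of this inequality for convex functions of Gaussian variables is standard; see for example \cite{PV18}.

\begin{proof}[Proof of Proposition \ref{prop:indet}]
Put $X := Z_{s,t}(g,h)$. Its variance is positive by \eqref{eq:diagram} with $n = 2$. Lemma \ref{lem:cumulant} gives $\E[(X - \E X)^{2k}] \geq (2k-1)!!\, \mathrm{Var}(X)^k$ for all $k$, so $X$ is unbounded. Let $\Phi$ be the standard normal distribution function. The function
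\begin{equation*}
\psi(r) := \Phi^{-1}\big(\mathbb{P}(X \leq e^r)\big)
\end{equation*}
is then finite and nonnegative on some half-line $[r_0,\infty)$.

We claim that $\psi$ is concave there. The variable $X$ is the limit in law of its analogues for the mollified SHE \cite{Tsa24}. By the Feynman--Kac formula, each of these is a positive mixture of exponentials of linear functionals of the noise. So is its conditional expectation given finitely many Gaussian coordinates. By H\"older's inequality and martingale convergence, $X$ is thus a limit in law of variables $e^{F}$, where $F$ is a convex function of finitely many independent standard Gaussians. Ehrhard's inequality \cite{Ehr83} states that
\begin{equation*}
\Phi^{-1}\big(\gamma(\lambda A + (1-\lambda)B)\big) \geq \lambda\, \Phi^{-1}(\gamma(A)) + (1-\lambda)\, \Phi^{-1}(\gamma(B)), \qquad 0<\lambda<1,
\end{equation*}
for convex sets $A,B$ of positive standard Gaussian measure $\gamma$. Apply it to the sublevel sets of $F$ and pass to the limit. This gives the concavity inequality at continuity points of $\psi$, and right continuity gives it everywhere.

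It follows that the law of $\log X$ has the density $\Phi'(\psi(r))\psi'(r)$ on $(r_0,\infty)$, and that $\psi(r) \leq Kr$ for some $K \geq 1$ and all large $r$. Markov's inequality gives $1 - \Phi(\psi(r)) \leq e^{-r}\E X$, so $\psi(r) \geq \sqrt r$ for large $r$. By concavity, for almost every large $r$,
\begin{equation*}
\psi'(r) \geq \frac{\psi(4K^2r^2) - \psi(r)}{4K^2r^2} \geq \frac{1}{4Kr}.
\end{equation*}
Hence $X$ has a density at least $\exp(-C \log^2 x)$ on some half-line $[x_0,\infty)$. For some $c>0$, this density is at least $c \exp(-(x-x_0)^{1/4})$. On the other hand,
\begin{equation*}
\int_0^\infty y^k e^{-y^{1/4}} \sin(y^{1/4})\, dy = 4\, \mathrm{Im}\, \frac{(4k+3)!}{(1 - \mathbf{i})^{4k+4}} = 0, \qquad k = 0,1,2,\dots.
\end{equation*}
For each $\lambda \in [-c,c]$, add the signed density $\lambda\, e^{-(x-x_0)^{1/4}} \sin((x-x_0)^{1/4})\, \mathbf{1}_{\{x > x_0\}}$ to the law of $X$. The resulting probability measures are distinct and have the same moments as $X$.
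\end{proof}

\end{document}
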